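# A short proof of the existence of high-girth Steiner triple systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorem of Kwan, Sah, Sawhney and Simkin that Steiner triple systems of arbitrarily high girth exist for all large admissible orders. The only results quoted are Chernoff's bound, Freedman's inequality and the Lovász local lemma. The proof combines an explicit absorber with a reweighted random greedy process, in which one supermartingale inequality controls all forbidden configurations.

## 1. Introduction

A *Steiner triple system* of order $n$ is a decomposition of $K_n$ into triangles. A *$(j,\ell)$-configuration* is a set of $\ell$ triples spanning at most $j$ vertices. Erdős conjectured the following in 1973.

**Theorem (Kwan, Sah, Sawhney and Simkin [12]).** *For every $g$ there is $n_0$ such that, for every $n\ge n_0$ with $n\equiv1,3\pmod 6$, some Steiner triple system of order $n$ has no $(j,j-2)$-configuration with $4\le j\le g$.*

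**Previous proofs.** The approximate version is due to Glock, Kühn, Lo and Osthus [9] and to Bohman and Warnke [2]. The 98-page paper [12] combines iterative absorption with a differential-equation analysis of a generalised high-girth process.

Delcourt and Postle [5] gave a conceptually more streamlined proof, which covers all Steiner systems. It takes 56 pages and quotes two substantial results: their refined absorber theorem [4], and a theorem on conflict-free matchings with reserves [3] (see also [8, 10]). The same machinery yields a minimum-degree version [6]. Keevash's short proof of the existence of designs [11] does not treat girth.

**What is new.** We prove the theorem in full without quoting any absorber, nibble or conflict-free matching theorem, and without iterative absorption. There are two main simplifications.

1. An absorber for a dense random reserve graph is built explicitly, by bisecting intervals and computing modulo 6 (Section 3).
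2. The random greedy process increases the weight of each triangle to compensate for its own risk of becoming forbidden (Section 5). Consequently the forbidden configurations need not be regularised, and their numbers need not be tracked. Upper bounds suffice, and they all come from one supermartingale (Lemma 9) and one tail estimate (Lemma 5).

We do not reprove the counting theorem of [12] or the generalisations in [5, 6].

**Borrowed ideas.** The outline (reserve, absorber of bounded multiplicity, randomly placed gadgets, approximate decomposition, completion) is that of [4, 5]. Solving a linear problem first and then realising its solution by gadgets follows [11]. The spheres and Lemma 3 come from [12], and Lemma 8 is the weight-shifting argument of [1]. Bounding configurations by moments of the final outcome of a process comes from [2, 12]. Lemma 5 is a weighted form of the disjointness argument of Erdős and Tetali. Reweighting to preserve expectations is familiar from Johansson's work on graph colouring, and finishing with the local lemma is as in [3, 10]. Everything we need from these sources is proved below.

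**Quoted tools.**

- *Chernoff.* A binomial variable with mean $m$ deviates from $m$ by at least $u$ with probability at most $2\exp(-u^2/(2m+u))$.
- *Freedman [7].* Suppose a martingale starts at 0, has increments of absolute value at most $K$, and has conditional variances summing to at most $v$. It ever reaches absolute value $u$ with probability at most $2\exp(-u^2/(2v+2Ku))$.
- *Local lemma.* Suppose each of finitely many bad events is determined by at most $g$ of a family of independent variables. Suppose that, for each variable, the probabilities of the bad events involving it sum to at most $1/(4g)$. Then with positive probability no bad event occurs. (This is the general local lemma, with each event given twice its probability as its parameter.)

## 2. Conventions

Fix $g\ge4$ and let $V=\{1,\dots,n\}$. We identify graphs with their edge sets and triples with triangles. A graph is *divisible* if its degrees are even and its number of edges is a multiple of 3. A *packing* is a set of edge-disjoint triples. It is *small* if it has at most $2g$ members.

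A *conflict* is an inclusion-minimal packing $F$ with $2\le|F|\le g$ and $|V(F)|\le|F|+2$. It suffices to find a Steiner triple system containing no conflict. The letter $F$ always denotes a conflict, and $F-T$ means $F\setminus\{T\}$. A set $Y$ of triples *blocks* a triple $T$ if $F-T\subseteq Y$ for some $F\ni T$.

**Lemma 1.** *Every conflict has $|V(F)|=|F|+2\ge5$. Let $X\subseteq V(F)$ be nonempty, with $|V(F)\setminus X|\ge3$. Then $X$ meets at least $|X|+1$ triples of $F$, unless $V(F)\setminus X$ is itself a triple of $F$, in which case $X$ meets exactly $|X|$. In particular, $V(F-T)=V(F)$ for all $T\in F$.*

*Proof.* Two edge-disjoint triples span at least five vertices, so $|F|\ge3$. By minimality, every $S\subsetneq F$ with $|S|\ge2$ spans at least $|S|+3$ vertices. Taking $S=F-T$ gives the first claim.

Put $Z=V(F)\setminus X$. If $Z\notin F$, the same inequality shows that $Z$ contains at most $|Z|-3$ triples of $F$. So $X$ meets at least $|F|-|Z|+3=|X|+1$ triples. If $Z\in F$, then $X$ meets $|F|-1=|X|$ triples. The last claim is the case $|X|=1$. ∎

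**Constants.** A triple lies in at most a constant times $n^{k-1}$ conflicts of size $k$. So there is $c_0=c_0(g)$ with
$$\sum_{F\ni T}(8/n)^{|F|-1}\le c_0\qquad\text{for every triple }T.\tag{1}$$
Put $C=4(c_0+1)$ and $\lambda=10C$. We then choose constants $\delta,p,\varepsilon>0$ in this order: $\delta$ is small in terms of $g$, $p$ is given by Proposition 2, and $\varepsilon$ is small in terms of $g$ and $p$. Finally, $n$ is large.

Constants in $O(\cdot)$ depend **only on $g$**. Those in $O_\varepsilon(\cdot)$ may also depend on $\varepsilon$, and $\tilde O(\cdot)$ hides a factor $(\log n)^{O(1)}$. An event holds *with very high probability* (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. We take union bounds over polynomially many such events without comment.

## 3. An explicit absorber

In this section we ignore girth.

**Proposition 2.** *There is an absolute constant $D\ge2$ with the following property. For every $\delta>0$ there is $p>0$ such that, for large $n$, there are graphs $R\subseteq H\subseteq K_n$ and a family $\mathcal T$ of triangles of $H$ satisfying:*

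1. *$H$ has maximum degree at most $\delta n$, and each pair lies in at most $D$ members of $\mathcal T$;*
2. *any two vertices have at least $p^2n/2$ common neighbours in $R$;*
3. *for every divisible $L\subseteq R$, the graph $(H\setminus R)\cup L$ decomposes into members of $\mathcal T$.*

*Proof.* All implicit constants in this proof are absolute. Take $\gamma$ small in terms of $\delta$, an integer $J$ with $2^{-J}\le\gamma/5$, and $p=\gamma/(8\cdot10^J)$. Let $R$ contain each pair independently with probability $p$. By Chernoff's bound, property 2 holds w.v.h.p.

**Step 1: bisection.** The *length* of a pair $u<v$ is $v-u$. If the length is at least 2, put $m=\lfloor(u+v)/2\rfloor$ and call $um$ and $mv$ the *children* of $uv$. Every pair has at most four parents.

Let $\Gamma$ consist of the descendants of edges of $R$ in generations $0,\dots,J$, together with all pairs of length at most $\lceil n/2^J\rceil$. Pairs in generation $J$ have at most this length, so $\Gamma$ is closed under taking children.

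Given a vertex $v$, at most $n\sum_{j\le J}4^j\le5^Jn$ pairs have a descendant containing $v$ in generations $0,\dots,J$. W.v.h.p. at most $2p5^Jn$ of these pairs lie in $R$. We may therefore fix $R$ so that property 2 holds and every degree of $\Gamma$ is at most
$$2^{J+1}\cdot2p5^Jn+2\lceil n/2^J\rceil\le\gamma n.$$

A *cell* is a triangle formed by an edge of $\Gamma$ and its two children, or a triangle contained in five consecutive integers. Cells are triangles of $\Gamma$, and each pair lies in $O(1)$ cells.

**Step 2: every divisible $L\subseteq R$ is a sum of cells modulo 6.** Regard graphs as vectors in $\mathbb Z^\Gamma$. Write $\equiv$ for congruence modulo the subgroup generated by the cells and $6\mathbb Z^\Gamma$. This relation preserves the parity of each weighted degree, and the total weight modulo 3.

Replace each edge by minus the sum of its children, longest edges first. This gives $L\equiv\sum_i\ell_ie_i$, where $e_i=\{i,i+1\}$. All weighted degrees are even, so, working along the path, all $\ell_i$ are even. Their sum is also a multiple of 3, hence of 6.

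For distinct $u,v,w,z$ we have the identity
$$uvw+uvz-uwz-vwz=2\,uv-2\,wz.$$
It gives $2e_i\equiv2e_j$ whenever $|i-j|\in\{2,3\}$, and hence for all $i,j$. Thus $L\equiv(\sum_i\ell_i)e_1\equiv0$. In other words, there are $\alpha_c\in\{0,\dots,5\}$ with
$$\sum_{\text{cells }c\,\supset\, e}\alpha_c=\mathbf 1_L(e)\pmod 6\qquad\text{for all }e\in\Gamma.\tag{2}$$

**Step 3: an absorber with extra vertices.** To attach a *sun* to a triple $uvw$, add a triangle on three new vertices. Join the first new vertex to $u,v$, the second to $v,w$, and the third to $w,u$. These nine edges decompose into three *corner* triangles, one at each of $u,v,w$. Alternatively we may *open* the sun by using only the new triangle. This leaves a path of length two over each of the pairs $uv$, $vw$, $wu$.

Attach six suns to each cell, and call their paths *primary*. For each $uv\in\Gamma$ and each set of six primary paths $um_1v,\dots,um_6v$, add a *switch*, defined as follows. Attach a sun to each triple $um_iv$, and let $w_i$ be its new vertex adjacent to both $u$ and $v$. Then add the hexagon $w_1\dots w_6$ and the triangle $w_2w_4w_6$.

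The switch decomposes into the corner triangles of its suns and $w_6w_1w_2$, $w_2w_3w_4$, $w_4w_5w_6$.

The switch together with its six primary paths also decomposes. Open its six suns. Each edge $um_i$ or $m_iv$ forms a triangle with the path over it. The remaining edges form the triangles
$$uw_1w_2,\quad vw_2w_3,\quad uw_3w_4,\quad vw_4w_5,\quad uw_5w_6,\quad vw_6w_1,\quad w_2w_4w_6.$$

Let $A_0$ be the union of all these suns and switches. Let $\mathcal T_0$ be the set of triangles of $A_0\cup R$ that contain a new vertex. There are $O(\gamma n^2)$ new vertices, each of degree $O(1)$. Vertices of $V$ have degree $O(\gamma n)$, and every edge lies in $O(1)$ members of $\mathcal T_0$.

Given a divisible $L\subseteq R$, open $\alpha_c$ of the suns at each cell $c$, and split the other suns at $c$ into corner triangles. By (2), the number of primary paths left over $e$ is $\mathbf 1_L(e)$ modulo 6. If $e\in L$, make a triangle from $e$ and one of these paths. Split the remaining paths over $e$ into sets of six, and decompose each set together with its switch. Decompose all other switches by themselves. We have decomposed $A_0\cup L$ into members of $\mathcal T_0$.

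**Step 4: embedding.** Map the new vertices into $V$ one at a time, keeping $V$ fixed. The *current graph* is the image of those edges of $A_0\cup R$ whose ends have both been mapped. Call a vertex *full* once it has received at least $\sqrt\gamma\,n$ new vertices. We never use a full vertex. So there are $O(\sqrt\gamma\,n)$ full vertices, and the current graph has maximum degree $O(\sqrt\gamma\,n)$.

When mapping $w$, avoid:

- the full vertices;
- the images of already mapped vertices within distance two of $w$ in $A_0$;
- the current neighbours of the images of already mapped neighbours of $w$.

This excludes $O(\sqrt\gamma\,n)<n$ vertices, and it ensures that distinct edges are mapped to distinct edges. Let $H$ and $\mathcal T$ be the images of $A_0\cup R$ and $\mathcal T_0$. ∎

Fix $R$, $H$ and $\mathcal T$ for the rest of the paper.

## 4. Making the absorber conflict-free

### 4.1 Spheres

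The *sphere* consists of a cycle $b_1\dots b_{2g+2}$ and two poles $q,q'$ joined to every $b_i$. Its triangles can be 2-coloured so that each colour class decomposes it. Call $qb_1b_2$ the *root*, all other triangles *faces*, and the vertices and edges outside the root *private*. The two colour classes give two decompositions into faces: one of the private edges, and one of the private edges together with the root.

**Lemma 3.** *Every nonempty small packing $S$ of faces has a private vertex lying in exactly one of its members. Consequently $|V(S)|\ge|S|+3$ if $|S|\ge2$.*

*Proof.* The members of $S$ use distinct edges of the cycle, and these edges form disjoint paths. An endpoint of such a path lies in exactly one member of $S$. We are done unless the only endpoints are $b_1$ and $b_2$. Since $|S|\le2g$, this forces $S=\{q'b_1b_2\}$, and we take $q'$. The second claim follows by induction from the case $|S|=2$. ∎

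We now go through $\mathcal T$ in a fixed order and place a sphere at each $T\in\mathcal T$. Identify the root with $T$. A *placement* is any map from the private vertices to $V$. Let $B$ be the set of faces placed so far. A placement is *valid* if:

- **(V1)** it embeds the sphere injectively, sends no private edge to an edge of $H$ or of an earlier sphere, and sends no private vertex to a vertex that has already received at least $\sqrt\delta\,n$ private vertices;
- **(V2)** adding its faces to $B$ creates no conflict.

If at least half of the placements are valid, choose a valid one uniformly at random. Otherwise stop.

From now on $B$ denotes the final set of faces, whether or not we stopped early. It contains no conflict. Each of its members belongs to exactly one sphere, and each pair lies in at most $D$ of its members. The union of $H$ and the spheres has maximum degree $O(\sqrt\delta\,n)$.

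For a function $y\ge0$ on triples, write $y[U]=\prod_{T\in U}y(T)$. Put $s=\lceil\log^2n\rceil$. Small packings $U_1,\dots,U_s$ are *separated* if no pair is covered by two of them and no placed sphere has faces in two of them. This is an event determined by the placements.

Let $\nu\ge0$ be a deterministic function on small packings. A random function $y$ is *$\nu$-bounded* if, for all small packings $U_1,\dots,U_s$,
$$\mathbb E\big(y[U_1]\cdots y[U_s]\,\mathbf 1_{\{U_1,\dots,U_s\text{ separated}\}}\big)\le\nu(U_1)\cdots\nu(U_s).$$

**Lemma 4.** *The function $\lambda\mathbf 1_B$ is $\rho$-bounded for some $\rho$ satisfying $\rho(\emptyset)=1$, $\rho(U)=O(n^{-|U|})$ and*
$$\sum_{F\ni T}\ \sum_{\emptyset\ne U\subseteq F-T}\rho(U)\,n^{-(|F|-1-|U|)}=O(\delta)\qquad\text{for every triple }T\notin\mathcal T.\tag{3}$$

*Proof.* For a nonempty small packing $S$, let $\pi(S)$ be the sum, over the members of $\mathcal T$, of the probability that a uniformly random placement there is injective and has $S$ among its faces. Put
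$$\rho(U)=\lambda^{|U|}\sum_{\text{partitions }\mathcal P\text{ of }U}\ \prod_{S\in\mathcal P}2\pi(S).$$

Suppose $U_1,\dots,U_s\subseteq B$ are separated, and partition each according to the spheres its members belong to. All the resulting parts lie in different spheres. Given the past, each placement is chosen with at most twice its uniform probability. Summing over the partitions and the spheres proves $\rho$-boundedness.

To estimate $\pi(S)$, fix one of the $O(1)$ ways of identifying $S$ with a set of faces. Suppose it uses $r$ root vertices. The number of members of $\mathcal T$ containing these $r$ vertices is $O(\delta n^{2-r})$ if $r\le1$, and $O(1)$ if $r\ge2$. The private vertices land correctly with probability $n^{r-|V(S)|}$. By Lemma 3, the contribution to $\pi(S)$ is $O(\delta n^{-|S|})$, except in the following two cases, where it is $O(n^{-|S|})$:

- $|S|=1$ and $r=2$, so the triple in $S$ contains an edge of $H$;
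- $|S|\ge2$ and $r=3$, so $V(S)$ contains a member of $\mathcal T$.

Hence $\rho(U)=O(n^{-|U|})$.

Now let $T\notin\mathcal T$ and $S\subseteq F-T$. In either exceptional case, $V(F)$ spans an edge of $H$ not contained in $T$. Only $O(\delta n^{k-1})$ conflicts $F\ni T$ of size $k$ do so, and each contributes $O(n^{1-k})$ to (3). Each of the other $O(n^{k-1})$ conflicts of size $k$ contributes $O(\delta n^{1-k})$. ∎

### 4.2 Two counting lemmas

**Lemma 5.** *Let $y$ be $\nu$-bounded and let $Z\subseteq V$. Let $\mathcal U$ be a fixed multiset of small packings, each of whose triples has at most one vertex in $Z$. Put $W=\sum_{U\in\mathcal U}y[U]$, and let $W_z$ be the same sum restricted to those $U$ with $z\in V(U)$. Then w.v.h.p.*
$$W\le\max\Big\{4\sum_{U\in\mathcal U}\nu(U),\ \ \log^3n\cdot\max_{z\notin Z}W_z\Big\}.$$

*Proof.* Let $m=\sum_U\nu(U)$. Let $\Sigma$ be the sum of $y[U_1]\cdots y[U_s]$ over all separated sequences from $\mathcal U$. Then $\mathbb E\Sigma\le m^s$.

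Suppose the inequality fails. Choose $U_1,\dots,U_s$ in turn. At each step forbid the vertices outside $Z$ that lie in an earlier $U_i$, or in a sphere with a face in an earlier $U_i$. Every pair covered by a member of $\mathcal U$ has an end outside $Z$, so any such sequence is separated.

Only $O(s)$ vertices are forbidden. Hence the permitted choices at each step have total weight at least $W-O(s)W/\log^3n\ge W/2$. It follows that $\Sigma\ge(W/2)^s>(2m)^s$. By Markov's inequality this has probability at most $2^{-s}$. ∎

**Lemma 6.** *Let $Y$ be a random set of triples that covers each pair at most $D$ times. Suppose $\mathbf 1_Y$ is $\nu$-bounded, where $\nu(U)=O(n^{-|U|})$. Let $P$ be a small packing on a set $Q$ of $O(1)$ vertices, some of which may be isolated. Let $Z\subseteq Q$ and $d\ge0$, and suppose that*

$$\text{every }X\subseteq Q\setminus Z\text{ meets at least }|X|-d\text{ triples of }P.$$

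*Then w.v.h.p. every injection $Z\to V$ has $\tilde O(n^d)$ injective extensions to $Q$ that map $P$ into $Y$.*

*Proof.* We use induction on $|Q\setminus Z|$, noting that the hypothesis persists when $Z$ is enlarged. Discard the triples contained in $Z$. The hypothesis gives $|P|\ge|Q\setminus Z|-d$, which settles the case $P=\emptyset$.

If some triple has exactly one vertex outside $Z$, that vertex has at most $D$ possible images. Add it to $Z$ and apply induction.

Otherwise apply Lemma 5 to the images of $P$ under all injective extensions. Here $\sum_U\nu(U)=O(n^{|Q\setminus Z|-|P|})=O(n^d)$. Also $W_z=\tilde O(n^d)$ by induction, since prescribing the preimage of $z$ enlarges $Z$. ∎

There are $O(1)$ isomorphism types of $(P,Q,Z)$, so we may apply Lemma 6 to all of them at once.

### 4.3 The placement succeeds

**Lemma 7.** *W.v.h.p. the following hold.*

1. *For every pair $e$, the set $B$ blocks $O(\delta n)$ triples containing $e$. Among the triples formed by $e$ and two edges of $R$, at least $p^2n/3$ are not blocked by $B$.*
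2. *A sphere is placed at every member of $\mathcal T$.*

*Proof.* Since $\lambda\ge1$, the function $\mathbf 1_B$ is $\rho$-bounded.

(1) Let $\mathcal S$ be a fixed set of triples containing $e$. Apply Lemma 5 with $y=\mathbf 1_B$, $Z=e$ and the multiset $\{F-T:T\in\mathcal S,\ F\ni T\}$. At most $D$ members of $\mathcal S$ lie in $\mathcal T$, so Lemma 4 gives $\sum\rho(F-T)=O(\delta|\mathcal S|+1)$.

To bound $W_z$, let $z\in V(F)\setminus e$. The only triple of $F$ that can equal $e\cup\{z\}$ is $T$. So, by Lemma 1, every $X\subseteq V(F)\setminus(e\cup\{z\})$ meets at least $|X|$ triples of $F-T$. Lemma 6 with $d=0$ gives $W_z=\tilde O(1)$.

Thus $B$ blocks $O(\delta|\mathcal S|)+\tilde O(1)$ members of $\mathcal S$. Apply this to the two families in the statement, using Proposition 2(2) for the second.

(2) Suppose that we stop at some member of $\mathcal T$, and consider a uniformly random placement there. It violates (V1) with probability $O(\sqrt\delta)$.

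Suppose it satisfies (V1) but creates a conflict $F$. Let $S\ne\emptyset$ be the set of new faces in $F$. By Lemma 3, some private vertex $z$ lies in exactly one member of $S$. There are $O(1)$ choices of $S$ and $z$ within the sphere. Fix one, and fix the images of all vertices other than $z$.

If $|S|=1$, the face in $S$ is blocked by $B$. By (1), this happens for $O(\delta n)$ images of $z$.

If $|S|\ge2$, then $Z=V(S)\setminus\{z\}$ has at least four vertices. By Lemma 1, every nonempty $X\subseteq V(F)\setminus Z$ meets at least $|X|+1$ triples of $F$, at most one of which is in $S$. Lemma 6, with $P=F\setminus S$ and $d=0$, leaves $\tilde O(1)$ images of $z$.

So the proportion of invalid placements is $O(\sqrt\delta)<1/2$. This contradicts the assumption that we stopped. ∎

When the conclusions of Lemma 7 hold, let $A$ consist of $H\setminus R$ and all private edges, and put $G=K_n\setminus(A\cup R)$. Then:

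> **(A)** For every divisible $L\subseteq R$, the graph $A\cup L$ decomposes into members of $B$.

Indeed, take the decomposition in Proposition 2(3). Decompose each triangle used there together with the private edges of its sphere. Decompose the private edges of every other sphere by themselves.

## 5. The reweighted process

A *main triangle* is a triangle of $G$ not blocked by $B$. A *reserve triangle* has one edge in $G$ and two in $R$, and is not blocked by $B$. Let $k(T)$ be the number of $G$-edges of $T$, so $k(T)$ is 3 or 1 respectively.

**Lemma 8.** *The main triangles can be given weights in $(0,2/n]$ so that the weights at each edge of $G$ sum to 1.*

*Proof.* Each $e\in G$ lies in $d_e\ge(1-\beta)n$ main triangles, where $\beta=O(\sqrt\delta)$. Let $\mathcal I_e$ be the family of 5-sets containing $e$ all of whose triples are main. Choosing vertices one at a time gives
$$|\mathcal I_e|\ge(1-\beta)(1-3\beta)(1-6\beta)n^3/6\ge n^3/7.$$

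For $I\in\mathcal I_e$ and a triple $T\subseteq I$, put $\psi_{e,I}(T)=-1/6$ if $|T\cap e|=1$, and $\psi_{e,I}(T)=1/3$ otherwise. Put $\psi_{e,I}(T)=0$ if $T\not\subseteq I$. The sum of $\psi_{e,I}$ over the triples containing a pair $f$ is 1 if $f=e$, and 0 otherwise. Hence the weights
$$\frac1n+\sum_{e\in G}\frac{1-d_e/n}{|\mathcal I_e|}\sum_{I\in\mathcal I_e}\psi_{e,I}(T)$$
sum to 1 at every edge of $G$. A triple lies in at most $n^2/2$ five-sets, each containing ten pairs. So the correction to $1/n$ has absolute value at most $12\beta/n$. ∎

### 5.1 Definition of the process

We maintain a packing $M$ of main triangles and weights $x(T)\ge0$. Initially $M=\emptyset$, main triangles have the weights from Lemma 8, reserve triangles have weight $1/n$, and all other triples have weight 0. A triple is *alive* if its weight is positive.

An alive main triangle $T'$ *threatens* an alive triple $T\ne T'$ if some conflict $F\supseteq\{T,T'\}$ has $F\setminus\{T,T'\}\subseteq B\cup M$. It does so *purely* if $F$ can be chosen with $F\setminus\{T,T'\}\subseteq M$. Let $\tau(T)$ be the total weight of the triangles that threaten $T$.

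Put $N=n^2$. One step of the process is as follows.

1. Select each main triangle $T^*$ with probability $x(T^*)/N$, these outcomes being mutually exclusive. With the remaining probability, select nothing.
2. If $T^*$ is selected, add it to $M$. Set to zero the weight of $T^*$, of every triple sharing an edge with $T^*$, and of every triple that $T^*$ threatened.
3. Whether or not anything was selected, multiply the weight of each surviving triple $T$ by
$$1+\frac{k(T)-1+\tau(T)}N,$$
where $\tau(T)$ is computed at the start of the step.

Throughout, $B\cup M$ contains no conflict and blocks no alive triple.

For an edge $e\in G$ not covered by $M$, let $m(e)$ and $r(e)$ be the total weights of the main and the reserve triangles containing $e$. The multiplier in step 3 is chosen to keep these sums nearly constant in expectation.

After $t$ steps, put
$$a_t=4\Big(1+\frac1{2N}\Big)^t,\qquad y=\lambda\mathbf 1_B+\mathbf 1_M+a_tx,\qquad W(T)=\sum_{F\ni T}y[F-T].$$
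The three terms of $y$ have disjoint supports. Let $W(T,z)$ be the part of $W(T)$ that comes from conflicts with $z\in V(F)$. The state is *good* if:

- **(G1)** $|m(e)-1|\le0.01$ and $r(e)\ge p^2/4$ for every uncovered $e\in G$;
- **(G2)** $W(T)\le C$ for every alive $T$;
- **(G3)** $W(T,z)\le n^{-1/2}$ for every alive $T$ and every vertex $z\notin T$;
- **(G4)** for distinct alive $T,T'$, the triangles that purely threaten both have total weight at most $n^{-1/2}$.

By (G1), the probabilities in step 1 sum to less than 1 in a good state. We stop, freezing all quantities, at the first state that is not good, or after $t^*=\lceil3N/\varepsilon\rceil$ steps. If the conclusions of Lemma 7 fail, we do not run the process and simply put $M=\emptyset$ and $x=0$.

A triangle $T'$ threatening $T$ contributes at least $a_tx(T')$ to $W(T)$. If the threat is not pure, it contributes at least $\lambda x(T')$. So in a good state,
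$$\tau(T)\le C/a_t,\qquad\text{and the pure threats to }T\text{ have weight at least }\tau(T)-0.1.\tag{4}$$
Since $\sum_{t\ge0}1/(Na_t)\le1$, the following bounds hold up to and including the final state:
$$x(T)\le\exp(C)/n\ \text{ for reserve }T,\qquad a_tx(T)=O_\varepsilon(1/n)\ \text{ for all }T.\tag{5}$$

### 5.2 The supermartingale

**Lemma 9.** *Condition on the placement of the spheres. For every packing $S$ with $|S|\le2gs$, the product $y[S]$ is a supermartingale.*

*Proof.* Once $y[S]$ is zero it remains zero. So consider a step from a good state with $y[S]>0$. Let $S'$ be the set of alive members of $S$. The other factors of $y[S]$ do not change.

Let $\kappa$ be the total weight of the main triangles whose selection would set $x(T)=0$ for some $T\in S'$. These triangles include the following at most $4|S'|$ families:

- for each $G$-edge $e$ of a member of $S'$, the alive main triangles containing $e$;
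- for each $T\in S'$, the pure threats to $T$.

The edges $e$ here are distinct, because $S$ is a packing.

Any two of these families intersect in weight at most $n^{-1/2}$. For two edges, the intersection has at most one triangle, and we use (5). For two families of threats, this is (G4). For an edge $e$ and the threats to $T$, the intersection is empty if $e\subset T$. Otherwise its weight is at most $W(T,z)$ for any $z\in e\setminus T$, and we use (G3).

By inclusion–exclusion, (G1) and (4),
$$\kappa\ge\sum_{T\in S'}\big(0.99\,k(T)+\tau(T)-0.1\big)-16|S'|^2n^{-1/2}\ge\sum_{T\in S'}\big(k(T)+\tau(T)-\tfrac14\big).\tag{6}$$

If all members of $S'$ survive, then $y[S]$ is multiplied by at most
$$\Phi=\exp\Big(\frac1N\sum_{T\in S'}\big(k(T)+\tau(T)-\tfrac12\big)\Big),$$
which accounts for the growth of both $x$ and $a_t$. A given $T\in S'$ is selected with probability at most $x(T)/N$, and in that case $y[S]$ is multiplied by at most $\Phi/(a_tx(T))$. In all other cases $y[S]$ becomes zero.

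Since $a_t\ge4$, the expected multiplier is at most
$$\Phi\cdot\Big(1-\frac\kappa N+\frac{|S'|}{4N}\Big).$$
This is at most 1, by (6) and the inequality $1+u\le\exp(u)$. ∎

Initially $y\le\lambda\mathbf 1_B+8/n$. Hence, for separated $U_1,\dots,U_s$, the **final** function $y$ satisfies
$$\mathbb E\big(y[U_1]\cdots y[U_s]\,\big|\,\text{spheres}\big)\le\prod_{i=1}^s\prod_{T\in U_i}\big(\lambda\mathbf 1_B(T)+8/n\big).$$
Expand the right side and apply Lemma 4, noting that subsets of separated packings are separated. We conclude that the final $y$ is $\mu$-bounded, where
$$\mu(U)=\sum_{U'\subseteq U}\rho(U')\,(8/n)^{|U\setminus U'|}=O(n^{-|U|}).\tag{7}$$

### 5.3 The process runs to the end

**Proposition 10.** *W.v.h.p. the final state is good, so the process runs for $t^*$ steps. Moreover, w.v.h.p. every vertex then lies in at most $\varepsilon n$ uncovered edges of $G$.*

*Proof.* Put $Y=B\cup M$ in the final state. This set covers each pair at most $D$ times, and $\mathbf 1_Y\le y$. So Lemma 6 applies to $Y$, with $\nu=\mu$. We check the four conditions in the final state.

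**(G3).** Let $T$ be alive and let $F$ contribute to $W(T,z)$. Then $F-T$ consists of $j$ alive triples and a set $P\subseteq Y$. We have $j\ge1$, because $Y$ does not block $T$.

By Lemma 1, every nonempty $X\subseteq V(F)\setminus(T\cup\{z\})$ meets at least $|X|+1-j$ triples of $P$. By Lemma 6 there are $\tilde O(n^{j-1})$ such conflicts. Each contributes $O_\varepsilon(n^{-j})$, by (5). Hence $W(T,z)\le n^{-1+o(1)}$.

**(G2).** An alive $T$ has an edge in $G$, so $T\notin\mathcal T$. For such triples, (1), (3) and (7) give
$$\sum_{F\ni T}\mu(F-T)\le c_0+O(\delta)\le C/4.$$
Apply Lemma 5 with $Z=T$ and $\mathcal U=\{F-T:F\ni T\}$. Together with (G3), it gives $W(T)\le C$.

**(G4).** Suppose $T^*$ purely threatens $T$ and $T'$, through conflicts $F$ and $F'$. Then $P=(F\cup F')\setminus\{T,T',T^*\}$ is a small packing contained in $M$. We claim that every nonempty $X\subseteq V(F\cup F')\setminus(T\cup T')$ meets at least $|X|+1$ triples of $F\cup F'$.

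Suppose first that $X\not\subseteq V(F)$. The set $X\setminus V(F)$ misses $T'\cup T^*$. By Lemma 1 it meets at least $|X\setminus V(F)|+1$ triples of $F'$, none of which lies in $F$. Also $X\cap V(F)$ meets at least $|X\cap V(F)|$ triples of $F$. The claim follows. The case $X\not\subseteq V(F')$ is symmetric.

In the remaining case, Lemma 1 gives the claim unless $V(F)=X\cup T$ and $V(F')=X\cup T'$. Then $F-T$ and $F'-T'$ each consist of $|X|$ triples meeting $X$. They span different vertex sets, so their union has at least $|X|+1$ triples. This proves the claim.

Thus $X$ meets at least $|X|$ triples of $P$. Lemma 6, with $Z=T\cup T'$ and $d=0$, leaves $\tilde O(1)$ choices of $T^*$. By (5), their total weight is at most $n^{-1+o(1)}$.

**(G1).** Fix $e\in G$. Let $\Delta_t$ be the change in $m(e)$, or in $r(e)$, from time $t$ to time $t+1$. Define it to be 0 if $e$ is covered by time $t+1$ or the process has stopped.

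Consider a step from a good state, and an alive $T\supset e$. The triple $T$ survives with probability $1-O(1/N)$. It dies while $e$ remains uncovered with probability
$$\frac1N\Big(\tau(T)+\sum_f\big(m(f)-x(T)\big)\Big),$$
where $f$ runs over the $k(T)-1$ other $G$-edges of $T$. Comparing with the multiplier in step 3, we see that the terms $\tau(T)$ cancel. The expected contribution of $T$ to $\Delta_t$ is
$$\frac{x(T)}N\Big(\sum_f\big(1-m(f)\big)+O_\varepsilon(1/n)\Big).$$

Let $\eta_t$ be the maximum of $|m(f)-1|$ over the edges uncovered at time $t$. The conditional mean of $\Delta_t$ then has absolute value at most $(3\eta_t+O_\varepsilon(1/n))/N$ for $m(e)$, and $O_\varepsilon(1/n)/N$ for $r(e)$. The same calculation shows that the conditional mean of $|\Delta_t|$ is $O(1/N)$.

Next, $|\Delta_t|\le2n^{-1/2}$. Indeed, reweighting adds $O(1/N)$. A selected $T^*\not\supset e$ shares an edge with at most three triples containing $e$. The triples containing $e$ that it threatens have total weight at most $W(T^*,z)\le n^{-1/2}$, where $z\in e\setminus T^*$.

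The conditional variances therefore sum to $O_\varepsilon(n^{-1/2})$. By Freedman's inequality, w.v.h.p. every partial sum of the $\Delta_t$ is within $n^{-1/5}$ of the sum of its conditional means. Hence $r(e)\ge p^2/3-o(1)$ while $e$ is uncovered, and
$$\eta_t\le2n^{-1/5}+\frac3N\sum_{u<t}\eta_u.$$
By induction, $\eta_t\le2n^{-1/5}(1+3/N)^t=o(1)$. This proves (G1), so the final state is good.

**Degrees.** Suppose a vertex $v$ lies in more than $\varepsilon n$ uncovered edges of $G$ in a good state. By (G1), the next step selects a triangle containing $v$ with probability at least $\varepsilon n/(3N)$. Fewer than $n/2$ such triangles are ever selected. So the probability that $v$ has more than $\varepsilon n$ uncovered edges after $t^*$ steps is at most
$$\mathbb P\big(\mathrm{Bin}(t^*,\varepsilon n/(3N))<n/2\big).$$
This binomial variable has mean at least $n$, so Chernoff's bound finishes the proof. ∎

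## 6. Proof of the theorem

Fix an outcome satisfying Lemma 7 and Proposition 10, and put $Y=B\cup M$. For each uncovered $e\in G$, independently choose an alive reserve triangle $T\supset e$, with probability $x(T)/r(e)$. By (G1), (5) and $a_{t^*}\ge6/\varepsilon$, the probability of choosing $T$ is at most
$$\frac{4x(T)}{p^2}\le\min\Big\{\frac{4\exp(C)}{p^2n},\ \frac{\varepsilon}{p^2}\,y(T)\Big\}.\tag{8}$$

There are two kinds of bad event, each determined by at most $g$ of the choices. We bound the sum of the probabilities of those involving the choice at $e$, conditionally on that choice being $T$.

*Two given triangles with different $G$-edges and a common $R$-edge are both chosen.* An edge of $R$ lies in at most $2\varepsilon n$ alive reserve triangles, since each is determined by an uncovered edge of $G$ at one of its ends. By the first bound in (8), these events contribute $O(\varepsilon/p^2)$.

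*For a given conflict $F$, all members of $F\setminus Y$ are chosen.* Since $Y$ contains no conflict and blocks no alive triple, this requires $|F\setminus Y|\ge2$. We have $y\ge1$ on $Y$ and $\varepsilon/p^2\le1$. So, by the second bound in (8) and by (G2), these events contribute at most $(\varepsilon/p^2)W(T)\le C\varepsilon/p^2$.

As $\varepsilon$ is small in terms of $g$ and $p$, the total is at most $1/(4g)$. By the local lemma, some choice avoids all bad events. Add the chosen triangles to $M$. We obtain a packing $M'$ in $G\cup R$ that covers every edge of $G$, and $B\cup M'$ contains no conflict.

Let $L$ be the set of edges of $R$ not covered by $M'$. The graph $K_n$ is divisible because $n\equiv1,3\pmod6$. The graph $A$ is divisible, by (A) applied to the empty graph. Since $L$ is obtained from $K_n$ by removing $A$ and the triangles of $M'$, it is divisible too.

By (A), the graph $A\cup L$ decomposes into members of $B$. Together with $M'$, this decomposition is a Steiner triple system of order $n$. It is contained in $B\cup M'$, so it contains no conflict. Hence it has no $(j,j-2)$-configuration with $4\le j\le g$. ∎
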